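\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T^2}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}

\begin{document}

\title[Generic complete mixing]{Generic complete mixing for the 2D Euler equations with integrable vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q31, 76B47, 76F25}

\keywords{Euler equations, mixing, \v Sver\'ak's conjecture, loss of compactness, point vortices}

\begin{abstract}
We study the unforced 2D Euler equations on the torus with vorticity in $L^1$. Using sixteen vortices of small circulation, we show that every smooth initial vorticity has a smooth perturbation, arbitrarily small in $L^1$, whose flow mixes the whole fluid to any prescribed accuracy. It follows that for a dense $G_\delta$ set of data in $L^1$ the Lagrangian solution is unique, its flow map is mixing along a sequence of times, and its vorticity orbit is not precompact. This proves the $L^1$ version of a conjecture of \v Sver\'ak.
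\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section_introduction}

An ideal incompressible fluid with zero mean velocity on $\T=\R^2/\Z^2$ obeys
\begin{equation}\label{euler}
 \omega_t+u\cdot\nabla\omega=0,\quad u=K*\omega,\quad \omega(0)=\omega_0 .
\end{equation}
Here $K=\nabla^\perp G$, $a^\perp=(-a_2,a_1)$, and $G$ is the solution of $\Delta G=2\pi(\delta_0-1)$ with mean zero. Thus $\omega$ is the vorticity divided by $2\pi$, and adding a constant to $\omega$ has no effect on the motion. The equations are preserved by the scaling $\lambda\omega(\lambda t)$, and smooth data have global smooth solutions \cite{wolibner}.

A \emph{flow} of a vector field $b$ is a jointly measurable family $\varphi_t$ of invertible measure preserving maps with $\varphi_t(x)=x+\int_0^tb(s,\varphi_s(x))\,ds$ for almost every $x$. A \emph{Lagrangian solution} of \eqref{euler} is a function $\omega(t)=\omega_0\circ\varphi_t^{-1}$, $t\geq0$, where $\varphi$ is a flow of $K*\omega$. This makes sense for $\omega_0$ in the space $L^1_0(\T)$ of integrable functions of mean zero, see \cite{bbc}.

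The vorticity is only rearranged by the flow, but it is expected to escape to ever finer scales. \v Sver\'ak conjectured that for generic bounded $\omega_0$ the orbit $\{\omega(t)\}$ is not precompact in $L^2$, see \cite{sverak,drivas_elgindi}. We prove the corresponding statement for integrable vorticity, in a strong form.

\begin{Th}\label{th_generic}
There is a dense $G_\delta$ set $\mathcal G\subseteq L^1_0(\T)$ with the following property. Every $\omega_0\in\mathcal G$ has exactly one Lagrangian solution, and there are times $t_n\to\infty$ such that
\[
 |\varphi_{t_n}(A)\cap B|\to|A|\,|B|\quad\mbox{for all measurable }A,B\subseteq\T
\]
and
\[
 \sup_{t_n/n\leq t\leq t_n}\|u(t)\|_{L^1}\to0 .
\]
In particular $\omega(t_n)\rightharpoonup0$ weakly in $L^1$, and the orbit $\{\omega(t):t\geq0\}$ is not precompact in $L^1$.
\end{Th}

This is a consequence of a theorem about smooth solutions. Call a solution \emph{$\delta$-mixed at time $T$} if $T\geq1/\delta$, $\sup_{\delta T\leq t\leq T}\|u(t)\|_{L^1}<\delta$, and
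\begin{equation}\label{mixed}
 \Big|\int_{\T}e^{2\pi i(k\cdot x+l\cdot\varphi_T(x))}\,dx\Big|<\delta
\end{equation}
for all $k,l\in\Z^2$ with $|k|,|l|\leq1/\delta$ and $l\neq0$.

\begin{Th}\label{th_smooth}
For every smooth $\omega_0$ of mean zero and every $\delta>0$, there is a smooth solution of mean zero with $\|\omega(0)-\omega_0\|_{L^1}<\delta$ which is $\delta$-mixed at some time.
\end{Th}

In physical terms, a drop of dye in a generic flow spreads evenly over the torus along the times $t_n$, with no stirring from outside. The same happens to every level set of the vorticity. The fluid is nearly at rest, outside a small set, for a set of times of upper density one. Theorem \ref{th_smooth} also expresses a very strong dependence on initial data: a perturbation with arbitrarily little total vorticity can erase all large-scale features of any flow. This includes the lowest Fourier modes, which are stable in the enstrophy norm.

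The exponent $1$ is optimal for complete mixing. If $p>1$, the embedding $W^{1,p}\subseteq L^2$ is compact, so conservation of energy keeps $\|u(t)\|_{L^1}$ away from zero for all smooth data that are $L^p$-close to a given $\omega_0\neq0$. Thus Theorem \ref{th_smooth} is false in $L^p$. Our perturbations carry a large amount of energy in their cores, and the proof uses this. We do not settle \v Sver\'ak's conjecture for bounded vorticity, where at most partial mixing is possible.

Inci and Li \cite{inci_li} showed that the solution map at a fixed time is nowhere locally uniformly continuous in Sobolev spaces, and interpreted this as rough dependence on initial data. Their proof combines the frozen-in vorticity with a small displacement of the flow map. For infinite time, Alazard and Said \cite{alazard_said} proved Yudovich's conjecture that the vorticity gradient is generically unbounded. Growth of gradients is compatible with precompactness of the orbit in every $L^p$. Actual loss of compactness is known from inviscid damping, for very regular data near special steady states \cite{bedrossian_masmoudi,ionescu_jia,masmoudi_zhao}. To our knowledge it had not been obtained for a generic, or even a dense, set of data in any $L^p$ space on a compact domain. Shnirelman \cite{shnirelman} studied how flows can be changed by a small external force acting for a long time. We also use forces, but only as an intermediate step. Generic uniqueness is obtained by the argument that Galeati \cite{galeati} used for velocities in $L^2$.

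The proof has two ingredients. The first, in Section \ref{section_removal}, is that small external forces on point vortices immersed in a flow can be replaced by further vortices. A tiny fast dipole bounces between the vortices, and its recoil supplies the force. Its whole itinerary is encoded in one initial impact parameter, found by the intermediate value theorem. The scattering of a dipole by a vortex is classical \cite{aref}. Steering a slow system by a fast chaotic one is an idea known from Hamiltonian dynamics, see \cite{gelfreich_turaev}, and Dorsz and Glass \cite{dorsz_glass} control point vortices by one rapidly moving vortex whose path is imposed from outside. Our dipole moves freely.

The second ingredient, in Section \ref{section_mixing}, is that small forces suffice to mix any flow. A weak neutral triple of vortices picks up a parcel of fluid and carries it across a fixed distance. On average over the starting point this lowers the energy of the surrounding flow, however complicated its vorticity has become. Repeating the operation brings the fluid almost to rest, and a second triple then stirs it.

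\section{A Lagrangian formulation with forced point vortices}\label{section_formulation}

We write $|x-y|$ for the distance on $\T$, $a\wedge b=a^\perp\cdot b$, and
\[
 K_0(x)=\frac{x^\perp}{|x|^2},\qquad m(r)=r\log\Big(e+\frac1r\Big).
\]
Near the origin $K-K_0$ is smooth and odd. If $|\omega|\leq M$, then $K*\omega$ is bounded and has modulus of continuity $Cm$, and weak-$*$ convergence of $\omega$ implies uniform convergence of $K*\omega$. Constants may depend on $M$.

Let $|\omega_0|\leq M$ and $\supp\omega_0\subseteq S$. For two invertible measure preserving maps $\varphi,\varphi'$, the velocities $u,u'$ of $\omega_0\circ\varphi^{-1}$ and $\omega_0\circ\varphi'^{-1}$ satisfy
\begin{equation}\label{kernel}
\begin{aligned}
 \|u-u'\|_{L^p}&\leq Cm\big(\|\varphi-\varphi'\|_{L^p(S)}\big),\qquad 1\leq p\leq\infty,\\
 \|u-u'\|_{L^\infty}&\leq C\|\varphi-\varphi'\|_{L^1}^{1/3}.
\end{aligned}
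\end{equation}
To see this, smooth $G$ in the disc of radius $r$ to obtain a kernel $K_r$ with $\|K-K_r\|_{L^1}\leq Cr$ and
\[
 |K_r(x)-K_r(y)|\leq C|x-y|\big((|x|+r)^{-2}+(|y|+r)^{-2}\big).
\]
By Young's inequality, the left sides of \eqref{kernel} are at most $Cr+C\log(e+1/r)\|\varphi-\varphi'\|_{L^p(S)}$ and $Cr+Cr^{-2}\|\varphi-\varphi'\|_{L^1}$ respectively. Now optimize in $r$.

We use a forced version of the vortex-wave system of Marchioro and Pulvirenti \cite{MP91}. A \emph{vortex flow} on $[0,T]$ consists of finitely many non-colliding paths $z_j(t)$ with strengths $\gamma_j\neq0$, a bounded \emph{background} $\omega_0$ vanishing near the points $z_j(0)$, and a flow $\varphi$ of $u+v$. Here
\[
 \omega(t)=\omega_0\circ\varphi_t^{-1},\qquad u=K*\omega,\qquad v=\sum_j\gamma_jK(\cdot-z_j),
\]
and we require
\begin{equation}\label{vortices}
 \gamma_j\dot z_j=\gamma_jU_j+F_j,\qquad U_j=u(z_j)+\sum_{k\neq j}\gamma_kK(z_j-z_k).
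\end{equation}
The \emph{forces} $F_j(t,z)$ are Lipschitz on each of finitely many time intervals. Note that $u$ denotes the velocity of the background only.

\begin{Lemma}\label{lemma_distance}
Let $\gamma\neq0$ and let $a:[0,T]\to\R^2$ be piecewise Lipschitz. Suppose that a path $q$ with $q(0)\neq0$ satisfies
\[
 |\dot q-\gamma K_0(q)+a(t)|\leq Cm(|q|)\quad\mbox{whenever }0<|q|\leq r_0 .
\]
Then $\log(e+1/|q(t)|)$ stays within a constant factor of its initial value. The factor does not depend on $q$.
\end{Lemma}

\begin{proof}
As in \cite{meyer}, use the stream function in the moving frame, $H=\gamma\log|q|+a^\perp\cdot q$. Since $\nabla^\perp H=\gamma K_0-a$, we have $|\dot H|\leq C\log(1/|q|)\leq C|H|$ for small $|q|$. The finitely many jumps of $H$ are bounded. Apply Gronwall's inequality in both time directions.
\end{proof}

The lemma applies to $q=\varphi_t(x)-z_j(t)$ with $a=F_j/\gamma_j$. So particles starting at a given distance from the vortices keep a positive distance from them. Consequently vortex flows exist as long as the vortices stay apart. Indeed, replace $K$ by $K_r$ in $v$, and solve the resulting system by the usual iteration for bounded vorticity \cite{MP94}, based on \eqref{kernel}. For small $r$ the support of $\omega$ never meets the region where $v$ was changed. The other particles are then moved by the true field $u+v$.

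The next lemma gives uniqueness and stability. It is a variant of the uniqueness theorem in \cite{lacave_miot}.

\begin{Lemma}\label{lemma_stability}
Let $(\varphi,z)$ be a vortex flow on $[0,T]$, possibly without vortices. Let $T_n\leq T$, let $z^n_j$ be continuous paths on $[0,T_n]$, and let $\varphi^n$ be a flow of
\[
 u^n+\sum_j\gamma_jK(\cdot-z_j^n)+e^n,\qquad u^n=K*\big(\omega_0\circ(\varphi^n_t)^{-1}\big).
\]
Assume that $\int_0^{T_n}\|e^n\|_{L^1}dt\to0$ and that, uniformly in $t$,
\[
 z^n_j(t)=z_j(0)+\int_0^t\big(U^n_j+\gamma_j^{-1}F_j(s,z^n)\big)\,ds+o(1),
\]
where $U_j^n$ is formed from $u^n$ and $z^n$. Then, uniformly on $[0,T_n]$,
\[
 \|\varphi_t^n-\varphi_t\|_{L^1}+|z^n(t)-z(t)|\to0 .
\]
\end{Lemma}

\begin{proof}
Let $S\supseteq\supp\omega_0$ be the complement of small discs about the points $z_j(0)$. Choose $R>0$ such that the $z_j(t)$ are at distance at least $4R$ from each other and from $\varphi_t(S)$. Put
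\[
 d=\min(|\varphi^n_t-\varphi_t|,R),\qquad\eta=\|d\|_{L^2(S)},\qquad\xi=|z^n-z| ,
\]
and work on the interval where $\xi\leq R$. By \eqref{kernel}, $\|u^n-u\|_{L^2}\leq Cm(\eta)$.

We also have $|u^n(z_j)-u(z_j)|\leq C\eta$. Indeed, the particles of $S$ with $d<R$ lie where $K(z_j-\cdot)$ is Lipschitz. The others have measure at most $\eta^2/R^2$, and $\int_A|K|\leq C|A|^{1/2}$ for every set $A$. Hence, with some $\epsilon_n\to0$,
\[
 \xi(t)\leq\Xi(t):=\epsilon_n+C\int_0^t(m(\xi)+\eta)\,ds .
\]
For a particle of $S$ with $d<R$,
\[
 \partial_td\leq\big(|u^n-u|+|e^n|\big)\circ\varphi^n_t+Cm(d)+C\xi .
\]
Since $m(d)\leq m(\eta)+d\log(e+1/\eta)$, we obtain
\[
 \frac d{dt}\eta^2\leq C\eta\,(m(\eta)+\xi)+2R\|e^n\|_{L^1}.
\]
So $Y=\eta^2+\Xi^2$ satisfies $\dot Y\leq Cm(Y)+2R\|e^n\|_{L^1}$. By Osgood's lemma $Y\to0$ uniformly, and in particular $\xi$ never reaches $R$. The discs removed from $S$ are arbitrarily small, so the claim follows.
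\end{proof}

When we apply this lemma, we check its hypotheses while $z^n$ is within a small fixed distance of $z$. The conclusion then shows that this distance is never reached.

Vortices can be \emph{guided} along given piecewise $C^1$ paths $\bar z_j$ which start at their present positions. Take a fine partition of time containing the corners, and on $[t_i,t_{i+1})$ apply the constant force $\gamma_j(\dot{\bar z}_j(t_i+)-U_j(t_i))$. Suppose that the distances between vortices are bounded below and that all other forces are bounded. Then, by \eqref{kernel}, $U_j$ has a modulus of continuity in $t$ independent of the partition. Hence
\begin{equation}\label{guiding}
 z_j-\bar z_j\to0,\qquad F_j-\gamma_j(\dot{\bar z}_j-U_j)\to0
\end{equation}
uniformly as the mesh tends to zero.

Finally, let $\psi=G*\omega$. The energy of the background and its rate of change are
\begin{equation}\label{energy}
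 \En=-\frac12\int\omega\psi=\frac1{4\pi}\|u\|_{L^2}^2,\qquad \frac{d\En}{dt}=-\int\omega\,v\cdot\nabla\psi .
\end{equation}
In the absence of forces, the quantity
\begin{equation}\label{hamiltonian}
 \mathcal H=\En-\sum_j\gamma_j\psi(z_j)-\sum_{j<k}\gamma_j\gamma_kG(z_j-z_k)
\end{equation}
is conserved.

\section{Removal of the forces}\label{section_removal}

\begin{Prop}\label{prop_removal}
There is an absolute constant $c_0>0$ with the following property. Let $\Gamma>0$, and consider a vortex flow on $[0,T]$ with smooth background $\omega_0$ and $N$ vortices, such that
\[
 |\gamma_j|\leq\Gamma/2,\qquad\sum_j|F_j|\leq c_0\Gamma^2 .
\]
Then $\varphi$ is a limit in $C([0,T];L^1)$ of flow maps of smooth solutions of \eqref{euler} whose data satisfy $\|\omega(0)-\omega_0\|_{L^1}\leq3(N+2)\Gamma$.
\end{Prop}

There is no restriction on $T$ or on the size of $\omega_0$. We prepare the proof with two lemmas. The first describes the forces which a bouncing dipole can exert.

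Let $z_1,\ldots,z_n\in\T$ be distinct, $n\geq2$. An \emph{edge} from $z_i$ to $z_j$ is a nonzero vector $E$ joining a lift of $z_i$ to a lift of $z_j$ in $\R^2$. It is \emph{visible} if the open segment contains no lift of any $z_k$. Visibility persists under small motions of the points. Define $X_E\in(\R^2)^n$ by
\[
 (X_E)_k=(\delta_{kj}-\delta_{ki})\frac{E^\perp}{|E|^2}.
\]

\begin{Lemma}\label{lemma_convex}
Any two of the points are joined by a chain of visible edges. The convex hull of the $X_E$, taken over the visible edges of length at most $3$, contains every $F$ with $\sum F_k=0$ and $\sum|F_k|\leq1/9$.
\end{Lemma}

\begin{proof}
Cutting an edge $E$ at the lifted points on it gives visible edges $E_l$ with $X_E=\sum_l(|E_l|/|E|)X_{E_l}$. This proves the first claim, and allows us to ignore visibility in the second.

Let $\xi\in(\R^2)^n$, and choose $i\neq j$ maximizing $|\xi_j-\xi_i|=:\osc\xi$. Take a unit vector $e$ with $(\xi_j-\xi_i)\cdot e^\perp=\osc\xi$, and an edge from $z_i$ to $z_j$ with $|E-2e|\leq1$. Then $\xi\cdot X_E\geq\frac19\osc\xi\geq\xi\cdot F$. So no linear functional separates $F$ from the hull.
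\end{proof}

The second lemma describes one bounce. Consider an unforced vortex flow containing vortices $z_1,\ldots,z_n$ with $1/2\leq|\gamma_k|\leq2$, and a \emph{dipole} with strengths $\pm\theta$ at the points
\[
 x_\pm=x\pm\tfrac12\theta\eps p^\perp .
\]
The number $\theta$ will be an absolute constant, and $\eps\to0$. Constants in $O(\cdot)$ may depend on $M$, on $n$, on a lower bound for the distances between the $z_k$, and on a bound for $|\log|p||$. The force of the dipole on $z_k$ is
\[
 f_k=-\theta\gamma_k\big(K(x_+-z_k)-K(x_--z_k)\big),
\]
and \eqref{vortices} gives
\begin{equation}\label{dipole}
\begin{aligned}
 \dot x&=\frac p{\eps|p|^2}+\sum_k\frac{\gamma_k}2\big(K(x_+-z_k)+K(x_--z_k)\big)+O(1),\\
 \theta^2\eps\,\dot p^\perp&=-\sum_kf_k+O(\eps\log(1/\eps)).
\end{aligned}
\end{equation}
Let $B_i$ be the disc of radius $\sigma=\eps^{1/4}$ about $z_i$. The \emph{impact parameter} relative to $z_i$ is
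\[
 b=\frac{(x-z_i)\wedge p}{\eps\gamma_i|p|^2}.
\]

\begin{Lemma}\label{lemma_scattering}
There are absolute constants $\theta\in(0,1)$ and $0<b_1<b_2$, and a continuous function $\Theta$ with $\Theta(b_1)-\Theta(b_2)\geq20$, such that the following holds for small $\eps$. If $x$ enters $B_i$ with $b\in[b_1,b_2]$, then it leaves $B_i$ transversally after a time $O(\eps\sigma)$. In between there is no collision, and $|p|$ changes by a bounded factor. At the exit $b=O(1)$, and $p$ has turned by an angle within $1$ of $\operatorname{sgn}(\gamma_i)\Theta(b)$.
\end{Lemma}

\begin{proof}
Replacing $(\eps,p)$ by $(\lambda\eps,p/\lambda)$ changes neither $x_\pm$ nor $b$. So, keeping $\sigma$ fixed, we may assume $|p|=1$ at the entry. Put $\gamma=\gamma_i$, $q=(x-z_i)/\eps$ and $q_\pm=q\pm\theta p^\perp/2$. In the time variable $t/\eps^2$,
\begin{equation}\label{three}
\begin{aligned}
 q'&=\frac p{|p|^2}+\frac\gamma2\big(K_0(q_+)+K_0(q_-)\big)\\
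 &\qquad+\theta\big(K_0(q_+)-K_0(q_-)\big)+O(\eps),\\
 (p^\perp)'&=\frac\gamma\theta\big(K_0(q_+)-K_0(q_-)\big)+O(\eps^2\log(1/\eps)).
\end{aligned}
\end{equation}
Letting $\eps\to0$ and then $\theta\to0$ gives the canonical system with Hamiltonian
\[
 \log|p|+\gamma\,\frac{q\wedge p}{|q|^2}.
\]
This system also conserves $L=q\wedge p$.

We first solve the limit system. By reflection we may take $\gamma>0$. Consider an orbit coming from infinity with $|p|=1$ and $L=\gamma b>0$. Let $\alpha=\arg p$, let $\beta$ be the angle from $q$ to $p$, and put $y=2\gamma L/|q|^2$. The two conservation laws give $|p|=e^{-y/2}$ and
\begin{equation}\label{lambert}
 ye^y=\frac{2\sin^2\beta}b .
\end{equation}
The equations of motion give
\[
 \alpha'=\frac{y\cos2\beta}{2L},\qquad\beta'=-\frac{(1+y)\sin^2\beta}L .
\]
Thus $\beta$ decreases from $\pi$ to $0$, while $|q|$ decreases to a positive minimum and returns to infinity. The total change of $\alpha$ is
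\[
 \Theta(b)=\int_0^{\pi/2}\frac{\cos2\beta}{\sin^2\beta}\,\frac y{1+y}\,d\beta ,
\]
with $y$ given by \eqref{lambert}. The integrand is bounded by $2/b$, so $\Theta$ is continuous. It is also at least $-2$, and it tends to $\sin^{-2}\beta-2$ as $b\to0$. By Fatou's lemma $\Theta(b)\to\infty$ as $b\to0$. This lets us fix $b_1$ and $b_2$.

We return to \eqref{three}. Consider the region $R\leq|q|\leq\sigma/\eps$, with $|p|\in[\frac12,2]$ and $|L|\leq8b_2$. By Taylor's formula, \eqref{three} differs from the limit system by at most $C|q|^{-2}$ in $q'$ and $C|q|^{-3}$ in $p'$, apart from the error terms displayed there. Here $C$ is absolute. Hence
\[
 |p'|+|L'|\leq C|q|^{-2}+O(\eps),
\]
while $|q|$ changes monotonically with speed at least $1/4$ if $R$ is large. On the way in and on the way out, $p$ and $L$ therefore change by at most $C/R+O(\sigma)$.

Fix $R$ so large that these changes are small, and that the orbits of the limit system turn by nearly $\Theta(b)$ inside $|q|\leq R$. These orbit pieces form a compact family, avoid $q=0$, and cross $|q|=R$ transversally. The lemma follows from continuous dependence for ordinary differential equations, by choosing first $\theta$ and then $\eps$ small.
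\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_removal}]
By scaling we may assume $\Gamma=1$. Put $c_0=\theta^2/60$. In each of five steps, we show that the flow map at hand is a limit of flow maps of a more special kind. All new vortices start in the interior of the set where $\omega_0=0$.

\emph{Step 1: the forces sum to zero.} Regard the forces as functions of $t$, and put $F=\sum F_j$. We add a vortex $z_0$ of strength $\gamma_0\downarrow0$, which takes up the reaction by winding around the torus.

Fix $r>0$ such that the discs of radius $4r$ about the lifted vortices are always disjoint, and $\omega_0$ vanishes on them at $t=0$. In $\R^2$ let
\[
 c(t)=c(0)-\gamma_0^{-1}\int_0^tF\,ds,\qquad|c(0)-z_1(0)|=3r .
\]
Cut $[0,T]$ into intervals of length comparable to $\sqrt{\gamma_0}$. At each endpoint $t$, choose a point within $3r$ of $c(t)$ and at distance at least $3r$ from all lifted vortices, starting with $c(0)$. Join consecutive points by segments, modified along circular arcs so as to avoid the discs of radius $2r$ about the vortices at the beginning of the interval. This at most doubles the length.

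Traversing each piece at constant speed gives a path $\bar z_0$. For small $\gamma_0$ it stays at distance at least $r$ from the vortices, and
\[
 \gamma_0|\dot{\bar z}_0|\leq2c_0+o(1),\qquad\gamma_0\big(\bar z_0(t)-\bar z_0(0)\big)=-\int_0^tF\,ds+o(1).
\]
Guide $z_0$ along $\bar z_0$ by a force $F_0$, and replace $F_1$ by $F_1-F-F_0$. By \eqref{guiding}, $\int_0^t(F+F_0)\,ds\to0$ uniformly. So Lemma \ref{lemma_stability} applies with $e^n=\gamma_0K(\cdot-z_0)$. The new forces have sum zero, and $\sum|F_j|\leq6c_0+o(1)<\theta^2/9$.

\emph{Step 2: all vortices are strong.} Replace each $z_j$ by two vortices $y_j^+$ and $y_j^-$ of strengths $1+\gamma_j$ and $-1$, and apply the force $F_j$ to $y_j^-$. Put
\[
 \zeta_j=y_j^+-y_j^-,\qquad c_j=y_j^++\zeta_j/\gamma_j .
\]
We take $c_j(0)=z_j(0)$ and let $\zeta_j(0)\to0$. If $U$ is the velocity generated by everything except this pair, then
\begin{align*}
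 \dot\zeta_j&=\gamma_jK(\zeta_j)+F_j+U(y_j^+)-U(y_j^-),\\
 \gamma_j\dot c_j&=\gamma_jU(y_j^+)+F_j+U(y_j^+)-U(y_j^-).
\end{align*}
By Lemma \ref{lemma_distance}, $\zeta_j$ never vanishes and tends to zero uniformly. Therefore Lemma \ref{lemma_stability} applies to the paths $c_j$.

We rename the vortices $z_1,\ldots,z_n$, where $n=2N+2$. Now $1/2\leq|\gamma_k|\leq3/2$, and the forces still satisfy $\sum F_k=0$ and $\sup_t\sum|F_k|<\theta^2/9$.

\emph{Step 3: one edge at a time.} By Lemma \ref{lemma_convex}, the vector $(F_k(t))$ lies in the interior of the convex hull of finitely many $\theta^2X_E$ with $E$ visible, relative to the subspace $\sum F_k=0$. The same edges work at nearby times. So $[0,T]$ splits into finitely many closed intervals, on each of which the force is a convex combination of the $\theta^2X_E$ over a fixed set of visible edges.

Subdivide these intervals finely. On each small interval apply the forces $\theta^2X_E(z)$ one after another, for times proportional to their weights at the left endpoint. The time integral of the force changes by $o(1)$, plus a term bounded by $C\int|z^n-z|$. The latter is already allowed for in the estimate of $\xi$ in Lemma \ref{lemma_stability}, so the new flows converge to the old one.

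We may therefore assume that there are times $0=t_0<\dots<t_J=T$ such that the force on $[t_{l-1},t_l]$ is $\theta^2X_{E_l}(z)$, with $E_l$ visible throughout that interval. We call this vortex flow the reference flow.

\emph{Step 4: no forces.} Remove the forces and add the dipole. Initially $p$ is a fixed unit vector, and $x$ enters $B_1$ with an impact parameter in $[b_1,b_2]$. This number is our only free parameter. By Lemma \ref{lemma_stability}, the solution depends continuously on it.

Let $\mathcal H(t)$ be the quantity \eqref{hamiltonian} formed without the dipole. Conservation of the full quantity shows that, when $x$ is outside the open discs $B_k$,
\begin{equation}\label{size_p}
 \theta^2\log|p(t)|=\mathcal H(0)-\mathcal H(t)+o(1).
\end{equation}
Thus $|\log|p||$ is bounded independently of $\eps$ while the $z_k$ stay near their reference paths.

Say that a closed interval $I$ of parameters is \emph{aimed at $z_i$} if the following holds. For all parameters in $I$, after the bounces prescribed so far, the dipole enters $B_i$. The state at this entry is continuous on $I$, the impact parameter maps $I$ onto $[b_1,b_2]$, and the direction of $p$ varies by less than $1$. The initial interval is aimed at $z_1$.

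Suppose that $I$ is aimed at $z_i$. Suppose also that, for all parameters in $I$, the $z_k$ are close to one configuration in which an edge $E$ from $z_i$ to $z_j$ is visible. We claim that a subinterval is aimed at $z_j$ after a flight along $E$.

By Lemma \ref{lemma_scattering}, the angle $\mu$ from $E$ to $p$ at the exit from $B_i$ is continuous on $I$ and sweeps an interval of length at least $16$. Choose a subinterval which $\mu$, taken modulo $2\pi$, maps onto $[-\eps^{1/3},\eps^{1/3}]$. At the exit, the line through $x$ in the direction $p$ passes within $O(\eps)$ of $z_i$. Outside the discs we have $f_k=O(\eps/\sigma^2)=O(\eps^{1/2})$. So by \eqref{dipole}, during a time $O(\eps)$, the vector $p$ changes by $O(\eps^{1/2})$ and $x$ stays within $O(\eps^{1/2})$ of that line. Meanwhile the $z_k$ move by $O(\eps)$.

Since $\eps^{1/3}\ll\sigma$, the dipole enters $B_j$ transversally before it meets any other disc. Its impact parameter there is
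\[
 b=-\frac{|E|\sin\mu+O(\eps^{1/2})}{\eps\gamma_j|p|}.
\]
This takes large values of both signs, and the intermediate value theorem proves the claim.

Next we compute the recoil. During a passage through $B_i$, the forces $f_k$ with $k\neq i$ are $O(\eps)$. So \eqref{dipole} gives
\[
 \int f_i\,dt=-\theta^2\eps\,(p_{\rm out}-p_{\rm in})^\perp+o(\eps),
\]
and the integral over a part of a passage is $O(\eps)$. During a flight, $\int|f_k|\,dt=o(\eps)$. A flight along $E$ has $p=|p|E/|E|+o(1)$, and together with the next passage it lasts
\begin{equation}\label{duration}
 \Delta t=\eps|p||E|(1+o(1)).
\end{equation}
It accounts for $-\theta^2\eps p^\perp$ at its starting vortex and $\theta^2\eps p^\perp$ at its final vortex. This equals $\theta^2X_E\Delta t+o(\eps)$. There are $O(1/\eps)$ flights in bounded time. Hence
\begin{equation}\label{recoil}
 \int_0^t(f_k)_k\,ds=\int_0^t\theta^2X_{E(s)}\,ds+o(1),
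\end{equation}
where $E(s)$ is the edge in use. Note that $X_E$ is unchanged when $E$ is reversed.

We now choose the itinerary by induction on $l$. Suppose that we have an aimed interval whose solutions have reached times $t_{l-1}+o(1)$, and have so far used the edges of the reference flow outside a set of times of measure $o(1)$. All errors are meant uniformly on the interval. The velocity field of the dipole tends to zero in $L^1$. So by \eqref{recoil} and Lemma \ref{lemma_stability}, these solutions are $o(1)$-close to the reference flow.

By the claim and Lemma \ref{lemma_convex}, we can pass to a subinterval for which the dipole reaches an endpoint of $E_l$ in a bounded number of flights. Then we let it fly back and forth along $E_l$, with
\[
 \Big\lfloor\frac1\eps\int_{t_{l-1}}^{t_l}\frac{dt}{\bar p(t)|E_l(t)|}\Big\rfloor
\]
flights in all. Here $\bar p=\exp((\mathcal H(0)-\mathcal H(t))/\theta^2)$ and $E_l(t)$ are computed on the reference flow.

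To justify this, continue the reference flow slightly beyond $t_l$ with the force $\theta^2X_{E_l}$. By \eqref{recoil} and Lemma \ref{lemma_stability}, our solutions stay $o(1)$-close to it. By \eqref{size_p}, $|p|=\bar p+o(1)$ during the flights. By \eqref{duration}, the time reached after any given number of these flights is then the same, up to $o(1)$, for all remaining parameters. Thus the claim can be applied at each bounce, and the last flight ends at time $t_l+o(1)$. This completes the induction. In the last stage we go slightly beyond $T$.

Any parameter in the last of these finitely many nested intervals gives an unforced vortex flow on $[0,T]$. Its flow map tends to that of the reference flow as $\eps\to0$.

\emph{Step 5: smooth vortices.} We use the localization theorem of Marchioro and Pulvirenti \cite{MP93}, see also \cite{butta_marchioro}. It concerns solutions of
\[
 \partial_t\mu_r+(K_0*\mu_r+b_r)\cdot\nabla\mu_r=0\quad\mbox{in }\R^2,
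\]
where $b_r$ is divergence free, and bounded and Lipschitz in space uniformly in $r$. Suppose that $\mu_r(0)$ has one sign and fixed mass, is supported in a disc of radius $r$, and is bounded by $Cr^{-2}$. Then the diameter of $\supp\mu_r(t)$ tends to zero with $r$, uniformly on $[0,T]$.

Replace each vortex of the unforced flow by such a smooth blob, and let $\varphi^r$ be the flow map of the resulting smooth solution of \eqref{euler}. Take $S$ and $R$ as in the proof of Lemma \ref{lemma_stability}. Work on the interval where each blob lies within $R$ of its vortex and $\sup_S|\varphi^r_t-\varphi_t|\leq R$.

On this interval the velocity acting on a blob, apart from its own $K_0$ part, is uniformly Lipschitz within distance $2R$ of the vortex. After cutting off its stream function, we can apply the localization theorem. So the centers of mass $z_j^r$ satisfy \eqref{vortices} up to $o(1)$, and on $\varphi^r_t(S)$ the blobs generate the field $\sum\gamma_jK(\cdot-z_j^r)+o(1)$. By \eqref{kernel} with $p=\infty$, the function
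\[
 Y=\sup_S|\varphi^r_t-\varphi_t|+|z^r-z|
\]
satisfies $Y(t)\leq o(1)+C\int_0^tm(Y)\,ds$. Hence $Y\to0$, and the interval is all of $[0,T]$. Since the complement of $S$ is arbitrarily small, $\varphi^r\to\varphi$ in $C([0,T];L^1)$.

The blobs have total mass at most $\frac52(N+1)+2\theta\leq3(N+2)$. This proves the proposition.
\end{proof}

\section{Complete mixing under small forces}\label{section_mixing}

We use the term $\delta$-mixed also for vortex flows, with $u$ the velocity of the background.

\begin{Prop}\label{prop_mixing}
Let $\omega_0$ be bounded and vanish on a disc, and let $\delta>0$. Then there is a vortex flow with background $\omega_0$ and six vortices, with $|\gamma_j|\leq\delta$ and $\sum|F_j|\leq\delta$, which is $\delta$-mixed at some time.
\end{Prop}

Again two lemmas come before the proof. A \emph{tripole} with center $z$, axis $d$ and strength $\gamma$ consists of vortices of strengths $\gamma,-2\gamma,\gamma$ at $z-d,z,z+d$. Fix $\nu=(1,1)/\sqrt2$, and fix $h\in\R^2$ with $|h|\leq1/4$ such that $1,h_1,h_2$ are rationally independent. For small $\rho$ we use the axis $\rho\nu$ and the parameters
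\[
 \gamma=\rho^{3/5},\qquad V=\gamma/\rho=\rho^{-2/5},\qquad t_0=\rho^{1/2}.
\]
A \emph{state} consists of three vortices within $\rho^3$ of the positions of such a tripole, and a background bounded by $M$ which vanishes near them.

Given a state, reset the time to $0$. Let $\bar u$ be the velocity of the solution of \eqref{euler} which starts from this background, without the vortices. The \emph{maneuver} with target $a\in\T$ moves the center as follows. During $[0,t_0]$ it goes to $a$ at constant speed, along a straight line of length between $1$ and $3$. After that
\begin{equation}\label{maneuver}
 \dot z=Vh+\bar u(t,z),\qquad t_0\leq t\leq t_0+1/V .
\end{equation}
We guide the vortices so that they stay within $2\rho^3$ of the corresponding tripole positions and end within $\rho^3$ of them. So a maneuver ends in a state. By \eqref{guiding}, its forces are $O(\gamma/t_0)=O(\rho^{1/10})$.

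\begin{Lemma}\label{lemma_damping}
Every maneuver changes $\En$ by at most $C\rho^2$ at any of its times. For each $\En_0>0$ there are $c,\rho_0>0$ such that, if $\rho<\rho_0$, every state with $\En\geq\En_0$ has a maneuver which lowers $\En$ by at least $c\rho^2$.
\end{Lemma}

\begin{proof}
The model field of the tripole is
\[
 w(q)=K_0(q-\nu)-2K_0(q)+K_0(q+\nu).
\]
It is $O(|q|^{-3})$ at infinity, hence integrable. The difference $V^{-1}v(z+\rho q)-w(q)$ has $L^1$ norm $O(\rho^2\log(1/\rho))$ on bounded sets, and $O(\rho)$ on the whole rescaled period cell. Moreover, for $y\in\T$,
\begin{equation}\label{decay}
 \int_{|q|\leq R}|v(z+y+\rho q)|\,dq\leq C_RV(1+|y|/\rho)^{-3}.
\end{equation}
In particular $\|v\|_{L^1}\leq CV\rho^2$. A maneuver lasts less than $2/V$, so the first claim follows from \eqref{energy}. For the same reason, the change of $\En$ on $[0,t_0]$ is $o(\rho^2)$.

By \eqref{kernel} and the concavity of $m$, the $L^1$ distance $\eta$ between $\varphi_t$ and the flow of $\bar u$ satisfies
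\[
 \dot\eta\leq CV\rho^2+Cm(\eta)\leq CV\rho^2+C\log(1/\rho)\,\eta .
\]
Hence $\eta\leq C\rho^2$, and the second estimate in \eqref{kernel} gives
\begin{equation}\label{free}
 \|u-\bar u\|_{L^\infty}\leq C\rho^{2/3}=o(\gamma).
\end{equation}

Suppose that the second claim is false. Then there is a sequence $\rho\to0$, with states satisfying $\En\geq\En_0$, such that every maneuver has energy change $\Delta\En(a)\geq-o(\rho^2)$. We may assume that the initial backgrounds converge weak-$*$ to some $\omega_*$. Let $\psi_*$ and $u_*$ be its stream function and velocity. Then $u_*\neq0$. By \eqref{kernel}, $\nabla\psi\to\nabla\psi_*$ uniformly during all maneuvers. We shall prove that, along a subsequence,
\begin{equation}\label{average}
 \rho^{-2}\int_{\T}\Delta\En(a)\,da\to-\frac{|D|}{4\pi}\|u_*(\cdot+h)-u_*\|_{L^2}^2
\end{equation}
for a fixed set $D$ of positive area. The right side is negative by the choice of $h$, so this is a contradiction. We may use one guided solution for all targets in a sufficiently small cell, so measurability in $a$ is not an issue.

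\emph{Step 1: the moving frame.} For $s\in[0,1]$ and $t=t_0+s/V$, put
\[
 \Omega_\rho(s,a,q)=\omega(t,z(t)+\rho q).
\]
Note that $z(t)\to a+sh$ uniformly. By \eqref{maneuver} and \eqref{free},
\begin{equation}\label{frame}
 \partial_s\Omega_\rho+\frac1\rho\dv_q\big((w-h)\Omega_\rho\big)=-\dv_q(e_\rho\Omega_\rho),
\end{equation}
where
\[
 e_\rho=\gamma^{-1}\big((u+v)(z+\rho q)-\bar u(z)-Vw(q)\big)\to0
\]
in $L^1_{\rm loc}(dq)$, uniformly in $s$ and $a$. Pass to a weak-$*$ limit $\Omega$, and define the bounded vector field
\[
 W(q)=\int_0^1\int_{\T}\Omega(s,a,q)\,\nabla\psi_*(a+sh)\,da\,ds .
\]
By \eqref{energy}, the left side of \eqref{average} tends to $-\int W\cdot w\,dq$. Multiplying \eqref{frame} by $\rho$ shows that $W$ is constant along almost every streamline of $w-h$.

These streamlines are the level curves of
\[
 \Psi(q)=\log\frac{|q-\nu||q+\nu|}{|q|^2}+h^\perp\cdot q .
\]
The function $\Psi$ has finitely many critical points, and we discard the critical levels. Since $w-h\to-h$ at infinity, each remaining level has exactly one unbounded component. Its other components are closed curves, and these lie in a fixed bounded set. Let $D$ be the union of all the closed curves. It is open, and it contains punctured neighborhoods of the three poles, so $|D|>0$.

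\emph{Step 2: the fluid ahead of the tripole.} Fix $\chi\in C_c^\infty(\R^2)$, $\Lambda\geq0$ and $s\in[0,1]$. Let $X$ be the trajectory of $\bar u$ which at time $t_1=t_0+s/V$ is at $z(t_1)+\rho\Lambda h$. Then
\begin{align*}
 \frac d{dt}\int\omega(t,X+\rho q)\chi(q)\,dq
 =\frac1\rho\int&\omega(t,X+\rho q)\\
 &\times\big((u+v)(X+\rho q)-\bar u(X)\big)\cdot\nabla\chi\,dq .
\end{align*}
We integrate over $[0,t_1]$. By \eqref{free}, the terms with $u$ and $\bar u$ contribute $O(\rho^{2/3}/(\rho V))=o(1)$.

For the term with $v$ we use \eqref{decay} with $y=X-z$. On $[0,t_0]$ the lift of $y$ moves a bounded distance, and its component in a fixed direction has speed at least $1/(2t_0)$. This interval contributes $O(Vt_0)=o(1)$. On $[t_0,t_1]$ we have $\dot y=-Vh+O(1)$ and $|y|\leq1/4+o(1)$. So $|y|\geq\frac12|h|(\rho\Lambda+V(t_1-t))$, and this interval contributes $O((1+\Lambda)^{-2})$. Hence
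\begin{equation}\label{upstream}
\begin{aligned}
 \int\Omega_\rho(s,a,q)\chi(q-\Lambda h)\,dq&=\int\omega(0,X(0)+\rho q)\chi(q)\,dq\\
 &\qquad+O((1+\Lambda)^{-2})+o(1),
\end{aligned}
\end{equation}
where the term $O((1+\Lambda)^{-2})$ is absent if $s=0$.

The field $\bar u$ does not depend on $a$. Therefore $a\mapsto X(0)$ is a measure preserving homeomorphism, and it converges uniformly to $a\mapsto a+sh$. It follows that the integral on the right of \eqref{upstream}, as a function of $a$, converges weak-$*$ to $\omega_*(a+sh)\int\chi$. Since $\nabla G$ is odd, $\int\omega_*\nabla\psi_*=0$. Thus
\[
 \int W(q+\Lambda h)\chi(q)\,dq=O((1+\Lambda)^{-2}).
\]
Outside $D$ we have $W=W_0(\Psi)$ almost everywhere, for some bounded function $W_0$. As $\Lambda\to\infty$, $\Psi(q+\Lambda h)\to h^\perp\cdot q$ locally in $C^1$. So $\int W_0(h^\perp\cdot q)\chi(q)\,dq=0$ for every $\chi$, and $W=0$ outside $D$.

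\emph{Step 3: the fluid carried by the tripole.} Let $\chi\in C_c^\infty(D)$ be constant on streamlines. By \eqref{frame}, $\partial_s\int\Omega_\rho\chi\,dq\to0$ uniformly. Together with \eqref{upstream} for $s=0$ and $\Lambda=0$, this gives $\int\Omega\chi\,dq=\omega_*(a)\int\chi$. Letting $\chi$ increase to the indicator function of $D$, we get
\[
 \int_DW\,dq=|D|\int_0^1\int_{\T}\omega_*(a)\nabla\psi_*(a+sh)\,da\,ds .
\]
The velocity $w-h$ has time average zero on each closed streamline. Hence $\int_DW\cdot(w-h)\,dq=0$, and
\begin{align*}
 \int W\cdot w\,dq=h\cdot\int_DW\,dq
 &=|D|\int_{\T}\omega_*(a)\big(\psi_*(a+h)-\psi_*(a)\big)\,da\\
 &=\frac{|D|}{4\pi}\|u_*(\cdot+h)-u_*\|_{L^2}^2 .
\end{align*}
This proves \eqref{average}.
\end{proof}

The second lemma concerns bounded, weakly continuous solutions of
\begin{equation}\label{transport}
 \partial_tf+\dv\big(f\,K*\mu\big)=0
\end{equation}
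on a bounded time interval, where $\mu(t)$ are signed measures of bounded mass. The cutoff argument in part (ii) is from \cite{lacave_miot}.

\begin{Lemma}\label{lemma_weak}
{\rm(i)} Let $(f^n,\mu^n)$ solve \eqref{transport} with uniform bounds. Then, along a subsequence, $f^n(t)$ converges weak-$*$ uniformly in $t$, $\mu^n$ converges weakly in space-time, and the limits solve \eqref{transport}.

{\rm(ii)} Let $\mu$ be the sum of a bounded function and finitely many point vortices. Suppose that the paths of the vortices are continuous, and are locally Lipschitz and non-colliding for $t>0$. Then \eqref{transport} has exactly one bounded solution for each bounded datum.
\end{Lemma}

\begin{proof}
(i) The derivatives $\partial_tf^n$ are bounded in $W^{-1,1}$, which gives the convergence of $f^n$. For a test function $\chi$, we have
\[
 \int f^n\nabla\chi\cdot K*\mu^n\,dx=-\int\sum_iK_i*(f^n\partial_i\chi)\,d\mu^n .
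\]
The integrand on the right converges uniformly in space-time, so we can pass to the limit.

(ii) Existence follows from (i) by mollifying $\mu$. Let $f(0)=0$. Away from the vortices the velocity is locally in $W^{1,1}$, so there $f^2$ also solves \eqref{transport} with zero datum \cite{diperna_lions}. Test this equation with a cutoff which vanishes near each vortex and is radial about it at scale $r$. The singular part of the velocity is tangent to circles, so the error is $O(r)$ on compact subintervals of $t>0$. Hence $\int f^2$ is constant for $t>0$. A fixed cutoff vanishing near the initial positions of the vortices shows that this constant is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_mixing}]
Let $\omega_0$ vanish on a disc $B$ of small radius $r_0$.

\emph{Step 1: stopping the flow.} Start a tripole in $B$ and apply Lemma \ref{lemma_damping} repeatedly. After finitely many maneuvers $\En<\En_0$. From then on we use a lowering maneuver when $\En\geq\En_0$, and any maneuver otherwise. This keeps $\En\leq\En_0+C\rho^2$ for as long as we wish.

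In this way we obtain vortex flows $\varphi^n$ on $[0,T_n]$, with $T_n\to\infty$, whose parameters $\rho$, strengths and forces tend to zero, and
\begin{equation}\label{rest}
 \sup_{T_n/n\leq t\leq T_n}\|u^n(t)\|_{L^2}\to0 .
\end{equation}
Since $\varphi^n_{T_n}$ preserves area, there is a fluid particle $x_n\in B$ such that $o_n=\varphi^n_{T_n}(x_n)$ is at distance at least $r_0/2$ from the final center of the tripole. Let $\vartheta^n$ be the vector of transported functions
\[
 \vartheta^n=\big(e^{2\pi ik\cdot(\varphi^n_{T_n})^{-1}}\big)_{|k|\leq1/\delta}.
\]
Along a subsequence, $o_n\to o$ and $\vartheta^n\rightharpoonup\vartheta$ weak-$*$. By \eqref{rest}, $\omega^n(T_n)$ tends weak-$*$ to a constant.

Call a vector of functions \emph{flat} if all its Fourier coefficients with $0<|l|\leq1/\delta$ have modulus less than $\delta$. This is a weakly open condition, and \eqref{mixed} says that the transported vector is flat at time $T$.

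\emph{Step 2: stirring a fluid at rest.} The shear flow with vorticity $\sin2\pi x_2$ transports any bounded function weakly to its average in $x_1$ as time tends to infinity. This is the Riemann-Lebesgue lemma. The same holds with the coordinates exchanged. So a long horizontal shear, followed by a much longer vertical shear, makes $\vartheta$ flat.

Consider a tripole with strength $1$ and axis $\nu/8$. The probability density $1+\sin2\pi x_i$ is a weak limit of occupation measures of smooth loops through $o$. Let the center run around such loops faster and faster. Then the vorticity of the tripole converges weakly in space-time to the second difference of this density along the axis, which is a nonzero multiple of $\sin2\pi x_i$. By Lemma \ref{lemma_weak}, there is therefore a piecewise smooth path $Z:[0,L]\to\T$ with $Z(0)=o$ such that the tripole centered at $Z$ makes $\vartheta$ flat at time $L$.

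For small $\kappa>0$, define a motion of a tripole of strength $\kappa$ as follows. For $0<t\leq1$ its center is $o$, and its axis $d(t)$ has length $t/8$, rotates with angular velocity $-3\kappa/(2|d|^2)$, and ends at $d(1)=\nu/8$. This is the angular velocity of a free tripole in the plane. For $1\leq t\leq1+L/\kappa$, the axis is $\nu/8$ and the center is $Z(\kappa(t-1))$.

In the first phase the velocity field is $O(\kappa)$ in $L^1$, so the scalar at $t=1$ tends weakly to $\vartheta$ as $\kappa\to0$. Up to a change of time, the second phase does not depend on $\kappa$. By Lemma \ref{lemma_weak}, the whole motion makes $\vartheta$ flat if $\kappa$ is small. By \eqref{guiding}, guiding this motion through a bounded ambient velocity requires forces $O(\kappa)$. We fix $\kappa$ so small that, in addition, these forces and the strengths add up to less than $\delta/2$.

\emph{Step 3: joining the two motions.} Fix $n$. Add the second tripole to the $n$th flow on $[0,T_n]$, keeping the forces on the first one unchanged. We guide its center along the fluid trajectory $\varphi^n_t(x_n)$, which avoids the first tripole. Its axis has a constant length $d_n$ and rotates with the free angular velocity.

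As $d_n\to0$, the field of the second tripole tends to zero in $L^1$. By Lemma \ref{lemma_stability}, the new flow converges to the old one. By \eqref{guiding}, the forces on the second tripole tend to zero. We choose $d_n\to0$ so fast that all conclusions of Step 1 remain true.

After time $T_n$, hold the second tripole rotating about $o_n$. Move the first one to $o_n+(\frac12,\frac12)$ in time $O(\rho^{1/2})$, keeping it at distance at least $r_0/4$ from $o_n$. This does not change the weak limits of the background and of the scalars.

Then guide the second tripole through the motion of Step 2, translated by $o_n-o$, from the moment at which its axis has length $d_n$. We can match the direction of the axis by the choice of its direction at time $0$. Guide the first tripole so that its displacement from the center of the second remains $(\frac12,\frac12)$. For large $n$, all strengths and forces obey the required bounds.

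Apply Lemma \ref{lemma_weak}(i) on this last time interval, whose length is bounded. The first tripole disappears in the limit. The limit background starts from a constant, so by part (ii) it stays constant and generates no velocity. In particular $u^n\to0$ uniformly on this interval. Again by (ii), the limit of the scalars is the solution described in Step 2, which ends flat. Together with \eqref{rest}, this shows that for large $n$ the flow is $\delta$-mixed at its final time.
\end{proof}

\section{Genericity of complete mixing}\label{section_generic}

We now combine the two propositions and apply Baire's theorem.

\begin{proof}[Proof of Theorem \ref{th_smooth}]
Let $\Gamma>0$ be small. Choose a smooth $\tilde\omega_0$ which vanishes on a disc and satisfies $\|\tilde\omega_0-\omega_0\|_{L^1}\leq\Gamma$. Apply Proposition \ref{prop_mixing} to $\tilde\omega_0$, with $\min(\delta/2,\Gamma/2,c_0\Gamma^2)$ in place of $\delta$. By Proposition \ref{prop_removal}, the resulting flow map is a limit of flow maps of smooth solutions with $\|\omega(0)-\tilde\omega_0\|_{L^1}\leq24\Gamma$.

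These solutions eventually satisfy \eqref{mixed}. By \eqref{kernel} and since $K\in L^1$, their velocities differ from the background velocity of the vortex flow by at most $C\Gamma+o(1)$ in $L^1$, with an absolute constant $C$. Subtracting the mean of $\omega(0)$ does not affect the motion, and leaves $\|\omega(0)-\omega_0\|_{L^1}\leq50\Gamma$. It remains to take $\Gamma$ small compared with $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_generic}]
The invertible measure preserving maps, modulo null sets, form a complete space under the metric
\[
 \operatorname{dist}(\varphi,\varphi')=\|\varphi-\varphi'\|_{L^1}+\|\varphi^{-1}-\varphi'^{-1}\|_{L^1}.
\]
Let $\omega_0$ be smooth, with flow $\varphi$. Let $\varphi^n$ be the flows of arbitrary Lagrangian solutions whose data $\omega_0^n$ converge to $\omega_0$ in $L^1$. Apply Lemma \ref{lemma_stability} without vortices, with
\[
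 e^n=K*\big((\omega_0^n-\omega_0)\circ(\varphi^n_t)^{-1}\big).
\]
It gives $\varphi^n_t\to\varphi_t$ in $L^1$, locally uniformly in $t$. The inverses converge too, because $\varphi_t^{-1}$ is Lipschitz. By \eqref{kernel}, the velocities converge in $L^1$.

For $n\geq1$, consider the smooth data of mean zero whose solutions are $1/n$-mixed at some time. By Theorem \ref{th_smooth} they are dense in $L^1_0(\T)$. By the previous paragraph, each of them has an open neighborhood with two properties. First, all Lagrangian solutions starting in it are $1/n$-mixed at that time. Second, any two of their flows are within distance $1/n$ on $[0,n]$. Let $\mathcal O_n$ be the union of these neighborhoods. By Baire's theorem, $\mathcal G=\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set.

Let $\omega_0\in\mathcal G$. The second property shows that $\omega_0$ has at most one Lagrangian solution. It also shows that the flows of smooth data converging to $\omega_0$ form a Cauchy sequence, locally uniformly in time. Let $\varphi$ be their limit. The vorticities converge in $L^1$ to $\omega(t)=\omega_0\circ\varphi_t^{-1}$, and the velocities converge in $L^1$ to $K*\omega$. Since all maps preserve measure, we can pass to the limit in the equation for the flow. So $\omega$ is a Lagrangian solution.

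By the first property, this solution is $1/n$-mixed at some time $t_n\geq n$. This gives the statement about $u$. By \eqref{mixed},
\[
 \int f(x)\,g(\varphi_{t_n}(x))\,dx\to\int f\int g
\]
for trigonometric polynomials $f$ and $g$. By approximation this holds for $f,g\in L^2$, and then for $f\in L^1$ and $g\in L^\infty$. Indicator functions give $|\varphi_{t_n}(A)\cap B|\to|A||B|$, and $f=\omega_0$ gives $\omega(t_n)\rightharpoonup0$.

Finally $\|\omega(t_n)\|_{L^1}=\|\omega_0\|_{L^1}$, and this is positive because the fluid at rest does not mix. So no subsequence of $\omega(t_n)$ converges in $L^1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{lacave_miot} C. Lacave, E. Miot: {\em Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex}, SIAM J. Math. Anal. 41 (2009), 1138-1163.
\end{thebibliography}

\end{document}
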